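\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}\newcommand{\Sph}{\mathbb S}\newcommand{\ZZ}{\mathbb Z}
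\newcommand{\PrK}{\mathrm{Pr}}\newcommand{\PrL}{\mathrm{Pr}^{\mathrm L}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Fun}{Fun}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator*{\colim}{colim}

\title{Fiber functors over almost rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every small stable symmetric monoidal $(\infty,n)$-category has a faithful fiber functor to the iterated module category of an almost commutative ring spectrum.
No duals, growth condition or hypothesis on the characteristic are needed.
For $n=1$, we recover every rigidly compactly generated stable category from almost modules by descent.
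We deduce that almost rings split all higher Galois extensions with small models, contain all higher roots of unity, and realize every multiplicative invariant of closed manifolds by a fully extended field theory.
\end{abstract}

\tableofcontents

\section{Introduction}

The Galois theory of a field becomes concrete once one chooses a separable closure, that is, one commutative ring over which all Galois extensions split.
For a tensor category the corresponding choice is a fiber functor to modules over a commutative ring, and Deligne and Milne identified such functors with torsors~\cite{DM}.
Their existence is a strong restriction.
In characteristic zero, Deligne proved that a fiber functor exists exactly when all dimensions are natural numbers~\cite{Del90}, and that a super fiber functor exists exactly when the category has moderate growth~\cite{Del02}.

Keidar extended the Deligne--Milne correspondence to presentably symmetric monoidal categories\footnote{Categories are $(\infty,1)$-categories, $n$-categories are $(\infty,n)$-categories, and commutative means $\mathbb E_\infty$.} and to the Galois extensions of Rognes~\cite{Rog,KeiA}.
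His theory can be categorified repeatedly, and new extensions can appear at every step.
The first of these is the category of super vector spaces, a $\mathrm B^2\ZZ/2$-Galois extension of the category of complex vector spaces~\cite{JF}.
The Galois closure of the derived category of $\mathbb C$ at this level is computed in~\cite{KeiB}.
For small higher categories, Johnson-Freyd and Reutter have announced a description of the Galois theory at all levels (see~\cite[\S1.4]{KeiB}).
These constructions adjoin new objects to an $n$-category, as do the known enlargements of targets for topological field theories~\cite{FST}.

One would like to know whether the resulting higher categories can be brought back to commutative algebra.
Fix an uncountable regular cardinal $\kappa$ and put $\PrK=\PrL_\kappa$, so that $\PrK\in\CAlg(\PrK)$~\cite{Aok}.
For a commutative ring spectrum $R$, let $\cD_1(R)=\cD(R)$ be its category of modules, and let
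\[
    \cD_{n+1}(R)=\Mod_{\cD_n(R)}(\PrK)
\]
be the $(n+1)$-category of $R$-linear presentable $n$-categories~\cite{Ste,Aok}.
Does every symmetric monoidal $n$-category map to $\cD_n(R)$ for some $R\neq0$?

The answer is negative for $n=1$.
Deligne's category $\mathrm{Rep}(\mathrm{GL}_t)$ over $\mathbb Q$ has an object of dimension $t$, for any $t\in\mathbb Q$~\cite{Del07}.
A nonzero rational commutative ring spectrum maps to a $2$-periodic field~\cite{BSY}, over which dimensions are integers.
We show that this obstruction, and every other one, disappears when modules are replaced by almost modules in the sense of Faltings and Gabber--Ramero~\cite{GR,HS}.

\begin{definition}\label{def:almost}
Let $T$ be the Cantor set.
Let $\Lambda$ be the pointed commutative monoid consisting of $0$ and of an element $e_U$ for each clopen $U\subseteq T$, with
\[
    e_Ue_V=\begin{cases}e_{U\cup V},&U\cap V=\emptyset,\\0,&\text{otherwise.}\end{cases}
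\]
For a commutative ring spectrum $k$, put $k[\Lambda]=k\wedge\Lambda$.
An \emph{almost $k$-algebra} is a commutative $k[\Lambda]$-algebra $R$.
It is \emph{split} if $k[\Lambda]\to R$ has a $k[\Lambda]$-linear retraction.
An $R$-module is \emph{almost zero} if its homotopy groups are killed by $e_U$ for all $U\neq\emptyset$.
We write $\cD^a_1(R)=\cD^a(R)$ for the quotient of $\cD(R)$ by these modules, and $\cD^a_{n+1}(R)=\Mod_{\cD^a_n(R)}(\PrK)$.
\end{definition}

\begin{remark}
If $R$ is split, then $k$ is a retract of the endomorphism ring $R_*$ of the unit of $\cD^a(R)$ (Lemma~\ref{lem:almost}).
On the other hand, the $e_U$ with $U\neq\emptyset$ are nilpotent.
Thus $\cD^a(R)$ describes a nonempty open part of $\operatorname{Spec}R$ without classical points, as Deligne's example requires.
\end{remark}

\subsection{Main results}

By a \emph{small stable $n$-category} we mean a small $n$-category whose $n$-morphisms form spectra and which is Cauchy complete at each level (\S\ref{subsec:small}).
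Any small $n$-category, linear or not, determines one.
A small stable $n$-category $\fc$ freely generates a presentable one, $\Ind\fc$.
We write $\Omega$ for the endomorphisms of the unit.

\begin{alphthm}[Existence of fiber functors, \S\ref{subsec:main}]\label{thm:A}
Let $n\ge1$, let $\fc$ be a small stable symmetric monoidal $n$-category, and put $k=\Omega^n\fc$.
There are a split almost $k$-algebra $R$ and a colimit-preserving $k$-linear symmetric monoidal functor
\[
    \Phi\colon\Ind\fc\longrightarrow\cD^a_n(R)
\]
which is split injective on every spectrum of $n$-morphisms of $\fc$.
\end{alphthm}

The proof follows the plan of~\cite{Del90}: we start with the lax monoidal functor $F=\hom(\one,-)$ and enlarge it until it becomes monoidal.
This requires writing each element $\psi$ of $F(X\otimes Y)$ as a sum of products, which for a dualizable object would force it to have finite rank.
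Our starting point is that \emph{a square-zero multiple of any matrix has rank at most one}.
If $e^2=0$, we can make $e\psi$ a single product after a split extension of $F$ (Lemma~\ref{lem:rank-one}).
The square-zero elements $e_U$ generate an idempotent ideal, so it is enough to decompose all the $e_U\psi$.

For $n>1$ the same construction replaces a symmetric monoidal $n$-category by a symmetric monoidal $(n-1)$-category, and we repeat it.
The scalars are now square-zero objects, chosen so that the scalars of the next level down factor through them.
This lets the single almost localization at the bottom correct all the levels above it (Proposition~\ref{prop:categorify}).
The idea of replacing retractions by retractions up to a higher retraction comes from the condensations of Gaiotto and Johnson-Freyd~\cite{GJF}.
Nonzero square-zero objects are never dualizable, so the induction needs the theorem for categories without duals even when $\fc$ has them.

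\subsubsection*{Tannaka duality}

A Tannakian category is recovered from a fiber functor by descent.
For general rigid tensor triangulated categories, Barthel, Hyslop and Ramzi construct geometric points whose targets are again abstract tensor triangulated categories~\cite{BHR}.
With almost rings one can keep both the commutative ring and the descent.

\begin{alphthm}[Tannaka duality, \S\ref{subsec:tannaka}]\label{thm:B}
Let $\cC$ be a stable presentably symmetric monoidal category which has compact unit and is generated by dualizable objects.
There are a cosimplicial commutative ring spectrum $R^\bullet$, with $R^0$ an almost $\Sph$-algebra, and a symmetric monoidal isomorphism
\[
    \cC\simeq\lim_{[j]\in\Delta}\cD^a(R^j).
\]
Here $\cD^a(R^j)$ is the localization of $\cD(R^j)$ at all $j+1$ almost structures coming from $R^0$.
\end{alphthm}

\subsubsection*{Galois extensions and field theories}

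Let $k$ be a field and $A$ a connected $\pi$-finite anima.
A faithful $A$-Galois extension $S$ in $\cD_{n+1}(k)$ is a local system of $k$-linear presentably symmetric monoidal $n$-categories $S_a$.
We say that it \emph{has a small model} if $S_a\simeq\Ind\fc$ for a small stable symmetric monoidal $n$-category $\fc$.

\begin{alphthm}[\S\ref{subsec:galois}]\label{thm:C}
Given any set of such Galois extensions with small models, with $n$ and $A$ allowed to vary, there is one split almost $k$-algebra $R$ such that each of them becomes trivial in $\cD^a_{n+1}(R)$.
\end{alphthm}

We do not know whether every presentable Galois extension has a small model, and we do not claim that $\cD^a_n(R)$ is Galois closed.
We can, however, arrange that it contains all higher roots of unity.
These form the Brown--Comenetz dual $I_{k^\times}$ of the sphere, which for $k=\mathbb C$ is the universal target of Freed and Hopkins for invertible field theories~\cite{FH}.
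Non-invertible theories can be realized as well.

\begin{corollary}[\S\ref{subsec:tqft}]\label{cor:intro}
Let $k$ be a field.
\begin{enumerate}
\item If $k$ is algebraically closed, there is a split almost $k$-algebra $R$ such that $\tau_{\ge0}\Sigma^nI_{k^\times}$ is a direct summand of the Picard spectrum of $\cD^a_n(R)$ for every $n\ge1$.
\item Let $\chi$ be a $k$-valued diffeomorphism invariant of closed oriented $n$-manifolds which takes finite disjoint unions to products.
Then $\chi$ is the partition function of a fully extended field theory with values in $\cD_n^a(R)$, for some split almost $k$-algebra $R$.
\end{enumerate}
\end{corollary}

\subsection{Organization}

Section~\ref{sec:almost} contains the almost algebra.
We treat almost modules in \S\ref{subsec:modules}, their categorification in \S\ref{subsec:isogenies}, and the decomposition of tensors in \S\ref{subsec:rank}.

Section~\ref{sec:fiber} proves Theorem~\ref{thm:A}.
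After setting up small higher categories in \S\ref{subsec:small} and square-zero objects in \S\ref{subsec:tower}, we lower the categorical level by one in \S\ref{subsec:lower} and carry out the induction in \S\ref{subsec:main}.

Section~\ref{sec:applications} proves Theorems~\ref{thm:B} and~\ref{thm:C} and Corollary~\ref{cor:intro}.

\section{Almost algebra}\label{sec:almost}

This section provides the two tools used in the induction.
Proposition~\ref{prop:categorify} recognizes isomorphisms of module categories, and Proposition~\ref{prop:extension} produces the maps to which it will be applied.

We write $\oplus$ for coproducts in a pointed category.
A map of commutative algebras is a \emph{split extension} if it has a retraction which is linear over the source.
Split extensions are closed under base change.
They are closed under transfinite composition, since a retraction onto the first term extends along each successive map.
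Hence they are closed under arbitrary tensor products.

A \emph{$\Lambda$-algebra} in a pointed presentably symmetric monoidal category is a commutative algebra under $\one[\Lambda]=\one\wedge\Lambda$.
The family $(e_U)$ is always indexed by the nonempty clopen sets.

\subsection{Almost modules}\label{subsec:modules}

Let $\fm$ be the fiber of the augmentation $\Sph[\Lambda]\to\Sph$, which sends each $e_U$ to zero.
The first part of the following lemma is an instance of~\cite{HS}; we give a direct proof.

\begin{lemma}\label{lem:almost}
The $\Sph[\Lambda]$-algebra $\Sph$ is idempotent, and a module $M$ is almost zero if and only if $\fm\otimes_{\Sph[\Lambda]}M=0$.
For an almost $k$-algebra $R$, the quotient functor $j^*\colon\cD(R)\to\cD^a(R)$ is a map in $\CAlg(\PrK)$, with fully faithful adjoints given by
\[
    j_!j^*=\fm\otimes_{\Sph[\Lambda]}-,\qquad j_*j^*=\hom_{\Sph[\Lambda]}(\fm,-).
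\]
Multiplication by $e_T$ on $R$ factors through $R\to R_*=j_*j^*R$.
If $R$ is split, then $k\to R_*$ has a retraction.
\end{lemma}
\begin{proof}
Write $T=\{0,1\}^{\mathbb N}$ and let $\Lambda_j\subseteq\Lambda$ be generated by the $2^j$ cylinders of length $j$.
Then $\ZZ[\Lambda_j]$ is a tensor product of copies of $\ZZ[\epsilon]/\epsilon^2$.
If the cylinders have weight one, $\operatorname{Tor}_i^{\ZZ[\Lambda_j]}(\ZZ,\ZZ)$ is concentrated in weight $i$.
The inclusion $\Lambda_j\subseteq\Lambda_{j+1}$ doubles weights, so it induces zero on $\operatorname{Tor}_i$ for $i>0$.
Thus $\ZZ\otimes_{\ZZ[\Lambda]}\ZZ\simeq\ZZ$, and $\Sph\otimes_{\Sph[\Lambda]}\Sph\simeq\Sph$ by the Hurewicz theorem.

If $\fm\otimes M=0$, then $M$ is a module over the quotient $\Sph$, so it is almost zero.
Conversely, if $M$ is almost zero, then $\fm\otimes\pi_iM=0$ for all $i$.
The $i$-connective spectrum $\fm\otimes\tau_{\ge i}M$ is therefore independent of $i$, and so it vanishes.
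Letting $i\to-\infty$ gives $\fm\otimes M=0$.

The formulas for the adjoints are those for the complement of an idempotent algebra.
Since $\fm$ and $\Sph[\Lambda]$ have countable homotopy groups, $\fm$ is $\kappa$-compact.
Hence $j_*$ preserves $\kappa$-filtered colimits, and $j^*$ lies in $\PrK$.
Evaluation at $e_T\in\pi_0\fm$ gives the required map $R_*\to R$.
If $R$ is split, follow it by the retraction to $k[\Lambda]$ and by the coefficient of $e_T$.
\end{proof}

\subsection{Isogenies and categorification}\label{subsec:isogenies}

Let $\cX\in\CAlg(\PrL)$, and let $(e_i)$ be a family of \emph{scalars}, i.e.\ endomorphisms of the unit.
They act on every $\cX$-module and on its category of arrows.

\begin{definition}
An arrow $f$ in a presentable $\cX$-module is an \emph{isogeny} if, for every $i$, the endomorphism $e_i\cdot\id_f$ factors in the category of arrows through an invertible arrow.
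The family $(e_i)$ is \emph{unimodular} if every isogeny in $\cX$ is invertible.
\end{definition}

Linear functors preserve isogenies, and so do the $\cX$-valued functors $\hom(c,-)$.
The latter are jointly conservative.
For a unimodular family, isogenies are therefore invertible in every $\cX$-module.

\begin{lemma}\label{lem:bottom}
The family $(e_U)$ is unimodular in $\cD^a(R)$.
\end{lemma}
\begin{proof}
Each $e_U$ acts by zero on the cofiber $C$ of an isogeny.
So $j_*C$ is almost zero, and $C\simeq j^*j_*C=0$.
\end{proof}

\begin{proposition}\label{prop:categorify}
Let $(e_i)$ be unimodular in $\cX$, and suppose that $e_i$ factors as $\one\xrightarrow{\iota_i}m_i\xrightarrow{p_i}\one$.
Let $f\colon\cM\to\cN$ be an arrow in $\Mod_\cX(\PrL)$ such that each endomorphism $m_i\otimes-$ of $f$ factors through an invertible arrow.
Then $f$ is invertible.

In particular, if $\cX\in\CAlg(\PrK)$ and the $m_i$ are $\kappa$-compact, they form a unimodular family of scalars in $\Mod_\cX(\PrK)$.
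\end{proposition}
\begin{proof}
For $a,b\in\cM$, let $h(f;a,b)$ be the arrow $\hom(a,b)\to\hom(fa,fb)$ of $\cX$.
It is functorial in the triple $(f;a,b)$, and is invertible whenever $f$ is.
So the first map in
\[
    h(f;a,b)\xrightarrow{\;m_i\otimes-\;}h(f;m_i\otimes a,m_i\otimes b)\longrightarrow h(f;a,b)
\]
factors through an invertible arrow.
Take the second map to be precomposition with $\iota_i\otimes a$ and postcomposition with $p_i\otimes b$.
The transformation $\iota_i\colon\id\Rightarrow m_i\otimes-$ is linear and natural in the module.
It identifies the composite with postcomposition with $p_i\iota_i\otimes b$, which is multiplication by $e_i$.
Hence $h(f;a,b)$ is an isogeny, and $f$ is fully faithful.

Let $g$ be the right adjoint of $f$, with counit $c_b\colon fgb\to b$.
By assumption $m_i\otimes b$ lies in the image of $f$, so $c_{m_i\otimes b}$ is invertible.
Naturality gives maps of arrows $c_b\to c_{m_i\otimes b}\to c_b$ whose composite is $e_i$ on $b$.
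Since $f$ is fully faithful, an endomorphism of the arrow $c_b$ is determined by its effect on $b$.
The composite is therefore $e_i\cdot\id$.
Thus $c_b$ is an isogeny, and $f$ is essentially surjective.
\end{proof}

\subsection{Decomposing tensors}\label{subsec:rank}

Write $\one[\epsilon]$ for the algebra of the pointed monoid $\{0,1,\epsilon\}$ with $\epsilon^2=0$.
Each $e_U$ defines a map $\one[\epsilon]\to\one[\Lambda]$.

\begin{lemma}\label{lem:rank-one}
Let $\cE\in\CAlg(\PrL)$ be pointed, let $\one[\epsilon]\to\one$ be an algebra map sending $\epsilon$ to $e$, and let $\beta\colon M\otimes M'\to\one$ be any map.
There are a split extension $\one\to Q$ and maps $r\colon M\to Q$, $s\colon M'\to Q$ whose product $M\otimes M'\to Q$ is $e\beta$ followed by the unit.
\end{lemma}
\begin{proof}
Consider $\mathbb N^2$-graded objects of $\cE$, and let $\tau$ replace all components outside $\{0,1\}^2$ by zero.
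This is a localization compatible with Day convolution.
Hence $\tau\Sym$ is the free functor to graded commutative algebras supported in $\{0,1\}^2$.
Put $M$ in degree $(1,0)$ and $M'$ in degree $(0,1)$, and set
\begin{align*}
    B&=\tau\Sym(M\oplus M')=\one\oplus M\oplus M'\oplus(M\otimes M'),\\
    D&=\tau\Sym(M\otimes M')=\one\oplus(M\otimes M').
\end{align*}
The universal property gives an algebra map $D\to B$.
Regrade by $(i,j)\mapsto i-j$.
Then $D$ is concentrated in degree zero and maps isomorphically onto the degree zero part of $B$.
So $D\to B$ is a split extension.

With $\one$ placed in degree $(1,1)$ we have $\tau\Sym(\one)\simeq\one[\epsilon]$.
Thus $\beta$ induces an algebra map $D\to\one[\epsilon]\to\one$, which is $e\beta$ on $M\otimes M'$.
Take $Q=B\otimes_D\one$.
\end{proof}

As in this proof, $\one\oplus N$ will denote the trivial square-zero extension by an object $N$.
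We write $[-,-]$ for internal homs.
Call a module over an algebra $F$ \emph{countable} if it is the coequalizer of two maps between countable sums of copies of $F$.

\begin{proposition}\label{prop:extension}
Let $\cE\in\CAlg(\PrL)$ be pointed, and let $H$ be a set of objects $h$ for which $[h,-]$ preserves sequential colimits.
Every $\Lambda$-algebra $F_0$ has a split extension $F_0\to F$ such that, for all $h\in H$ and all $U$, the endomorphism $e_U$ of the $F$-module $[h,F]$ factors through a countable $F$-module.
\end{proposition}
\begin{proof}
Suppose $F_j$ has been constructed.
For each pair $(h,U)$, apply Lemma~\ref{lem:rank-one} in $\Mod_{F_j}(\cE)$ to $e_U$ and the evaluation
\[
    (F_j\otimes h)\otimes_{F_j}[h,F_j]\longrightarrow F_j.
\]
Let $F_{j+1}$ be the tensor product of the resulting algebras over $F_j$, and put $F=\colim_jF_j$.
This is a split extension of $F_0$.

Fix $h$.
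For each $U$ we have maps $r\colon h\to F_{j+1}$ and $s\colon[h,F_j]\to F_{j+1}$.
Multiplication by $r$ is adjoint to an $F_{j+1}$-linear map $y\colon F_{j+1}\to[h,F_{j+1}]$.
The formula for the product of $r$ and $s$ says that
\[
    [h,F_j]\xrightarrow{\;s\;}F_{j+1}\xrightarrow{\;y\;}[h,F_{j+1}]
\]
is $e_U$ times the natural map, as a map of $F_j$-modules.
Put $N_j=F\otimes_{F_j}[h,F_j]$, with transition maps $t_j$.
Then $\colim_jN_j\simeq[h,F]$, and every $e_Ut_j$ factors through $F$.

These factorizations need not be compatible as $j$ varies, so we use two of them.
Write $U=V\sqcup W$ with $V,W$ nonempty and clopen.
Let
\[
    \Theta_i=\Bigl(\bigoplus_jN_{j+i}\rightrightarrows\bigoplus_jN_{j+i}\Bigr)
\]
be the telescope diagram of the sequence shifted by $i$.
The transition maps define $t\colon\Theta_i\to\Theta_{i+1}$, an isomorphism on coequalizers.
Let $P=\bigoplus_jF$.

The source component of $e_Vt\colon\Theta_0\to\Theta_1$ factors through a map $P\to\bigoplus_jN_{j+1}$.
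Precomposing both arrows of $\Theta_1$ with this map gives a diagram $\Theta'=(P\rightrightarrows\bigoplus_jN_{j+1})$, through which $e_Vt$ factors.
The target component of the composite $\Theta'\to\Theta_1\xrightarrow{e_Wt}\Theta_2$ factors through a map $\bigoplus_jN_{j+1}\to P$.
Postcomposing both arrows of $\Theta'$ with this map gives a diagram $(P\rightrightarrows P)$, through which that composite factors.

Hence $e_We_Vt^2=e_Ut^2$ factors through $(P\rightrightarrows P)$.
Passing to coequalizers proves the claim.
\end{proof}

\section{Fiber functors}\label{sec:fiber}

We now prove Theorem~\ref{thm:A}.
The extensions are all made among small higher categories, and we pass to presentable ones only when we localize.

\subsection{Small higher categories}\label{subsec:small}

Let $\cV\in\CAlg(\PrL)$.
An object $x$ of a presentable $\cV$-module is \emph{atomic} if the $\cV$-valued functor $\hom(x,-)$ preserves colimits and the $\cV$-action.
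Let $\Mod_\cV^{\mathrm{at}}$ be the category of modules generated by atomic objects under colimits and the action, with the linear left adjoints that preserve atomic objects.
Ramzi proved that it is presentable and that its colimits are computed in $\Mod_\cV(\PrL)$~\cite{Ram}.
External products of atomic objects are atomic, and
\begin{equation}\label{eq:kunneth}
    \hom(x\boxtimes x',y\boxtimes y')\simeq\hom(x,y)\otimes\hom(x',y')\qquad(x,x'\text{ atomic}),
\end{equation}
by tensoring the defining adjunctions.
So $\Mod_\cV^{\mathrm{at}}$ is presentably symmetric monoidal.
It is pointed if $\cV$ is.
Its objects are the enriched presheaf categories, and we use them to represent Cauchy complete $\cV$-enriched categories.

\begin{definition}
Put $\cV_0=\cW_0=\Sp$, and
\[
    \cV_n=\Mod_{\cV_{n-1}}^{\mathrm{at}},\qquad\cW_n=\Mod_{\cW_{n-1}}(\PrK).
\]
Their objects are the \emph{small} and the \emph{presentable stable $n$-categories}, respectively.
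Define colimit-preserving symmetric monoidal functors $\Ind\colon\cV_n\to\cW_n$ inductively, starting with the identity, by $\Ind\fc=\cW_{n-1}\otimes_{\cV_{n-1}}\fc$.
\end{definition}

The module $\Ind\fc$ lies in $\PrK$ because it is generated by the $\kappa$-compact objects $w\otimes x$, with $w$ $\kappa$-compact and $x$ atomic.
For atomic $x$, base change of the defining adjunction gives $\hom_{\Ind\fc}(x,y)\simeq\Ind\hom_\fc(x,y)$.

In both towers $\Omega$ is right adjoint to the formation of module categories.
A $k$-linear structure on $\cX\in\CAlg(\cW_n)$, i.e.\ a map $\cD_n(k)\to\cX$, is thus a ring map $k\to\Omega^n\cX$.
We have $\cD^a_n(R)\in\CAlg(\cW_n)$ and $\Omega^n\cD^a_n(R)=R_*$.

\begin{definition}
Let $\fc$ be an object of $\cV_n$ or $\cW_n$.
For $n\ge1$, a \emph{boundary} $\sigma$ in $\fc$ consists of two maps $x,y\colon\one\to\fc$ (that is, atomic or $\kappa$-compact objects, respectively) and a boundary $\sigma'$ in $\hom(x,y)$.
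Its \emph{spectrum of $n$-morphisms} is $\fc(\sigma)=\hom(x,y)(\sigma')$.
For $n=0$ there is one boundary, and $\fc(\sigma)=\fc$.
\end{definition}

These spectra are functorial in $\fc$ and are unchanged by $\Ind$.

\begin{remark}\label{rmk:split}
Let $\fb\in\CAlg(\cV_n)$.
By restriction along $\Mod_{\Omega\fb}(\cV_{n-1})\to\fb$, the hom objects of a $\fb$-module are functorially $\Omega\fb$-modules.
So a split monomorphism of $\fb$-modules induces split monomorphisms of $\Omega\fb$-modules on hom objects, and of $\Omega^n\fb$-modules on spectra of $n$-morphisms.
In particular, $\Omega$ preserves split extensions.
\end{remark}

\begin{remark}\label{rmk:linearize}
The enriched presheaf functor is symmetric monoidal and compatible with change of enrichment, and the Yoneda embedding is fully faithful~\cite{RZ}.
Applying it one level at a time turns a small symmetric monoidal $n$-category with spectra of $n$-morphisms into an object of $\CAlg(\cV_n)$, without changing these spectra.
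This covers categories enriched in abelian groups at the top level.
For a plain $n$-category one first applies $\Sigma^\infty_+$ to the animae of $n$-morphisms; we call the result its \emph{linearization}.
\end{remark}

\subsection{A tower of square-zero objects}\label{subsec:tower}

\begin{construction}
Let $\mathfrak d$ be the ordinary category with objects $1$, $M$ and a zero object, whose nonzero non-identity morphisms are
\[
    \iota\colon1\to M,\qquad p\colon M\to1,\qquad p\iota\colon1\to1,
\]
with $\iota p=0$.
Give it a strictly commutative tensor product with strict unit $1$, by declaring a product of two objects or morphisms to be zero unless one factor is $1$ or $\id_1$.
The interchange law holds because $\id_1$ factors only as $\id_1\circ\id_1$, and because a composite through $1$ of two morphisms other than $\id_1$ is zero.

Define an ordinary symmetric monoidal category $\mathfrak l$ as follows.
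Its objects are a zero object and the locally constant functions $T\to\{1,M\}$.
We write $M_U$ for the function with value $M$ exactly on $U$.
Its nonzero morphisms are the locally constant families of nonzero morphisms of $\mathfrak d$.
Composites and tensor products are formed pointwise, and are declared zero if they vanish at some point.
The monoid of objects of $\mathfrak l$ and the endomorphism monoid of its unit are both $\Lambda$, and $e_U$ factors through $M_U$.
\end{construction}

\begin{lemma}\label{lem:tower}
There are $\Lambda$-algebras $\fb_n$ in $\cV_n$ with $\fb_0=\Sph[\Lambda]$ and $\Omega\fb_n\simeq\fb_{n-1}$, with the following property for $n\ge1$.
The scalar $e_U$ of $\fb_n$, given by the $\Lambda$-algebra structure of $\fb_{n-1}$, factors through the atomic object $M_U\in\fb_n$, given by the $\Lambda$-algebra structure of $\fb_n$.
\end{lemma}
\begin{proof}
Put $\cV=\cV_{n-1}$.
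Let $\mathcal L$ be the category of functors $\mathfrak l^{\mathrm{op}}\to\cV$ preserving the zero object, with Day convolution.
It is generated by the pointed representable functors, which are atomic and closed under tensor products.
So $\mathcal L\in\CAlg(\cV_n)$ and $\Omega\mathcal L\simeq\one_\cV[\Lambda]$.
The monoid of objects gives a map $\Fun(\Lambda,\cV)\to\mathcal L$ which kills the component of $0\in\Lambda$.
The quotient by this component is $\one_{\cV_n}[\Lambda]$, so $\mathcal L$ is a $\Lambda$-algebra in $\cV_n$.

Let $\fb_n$ be the category of modules in $\mathcal L$ over $\fb_{n-1}\otimes_{\one_\cV[\Lambda]}\one_{\mathcal L}$.
Since the unit of $\mathcal L$ is atomic, $\hom(\one_{\mathcal L},-)$ commutes with this relative tensor product, and $\Omega\fb_n\simeq\fb_{n-1}$.
The factorization comes from $\mathfrak l$.
\end{proof}

\subsection{Lowering the categorical level}\label{subsec:lower}

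Fix $n\ge1$ and $\fa\in\CAlg(\cV_n)$, and put $\cV=\cV_{n-1}$.
Write $h^X=\hom(X,-)\colon\fa\to\cV$ and $\Gamma=h^\one$.
We need the enriched Day convolution, which we obtain from the ordinary one.

\begin{lemma}\label{lem:day}
There is a presentably symmetric monoidal $\cV$-algebra $\cE$ of $\cV$-linear colimit-preserving functors $\fa\to\cV$, with pointwise colimits and $\cV$-action, such that:
\begin{enumerate}
\item The unit is $\Gamma$. For atomic $Y$, the functor $h^Y$ lies in $\cE$ and $[h^Y,N]\simeq N(-\otimes Y)$.
\item A commutative algebra in $\cE$ gives a lax symmetric monoidal functor $\fa\to\cV$ under $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\lambda$ such that $\cV\to\fa$ is a map in $\CAlg(\PrL_\lambda)$.
Atomic objects are then $\lambda$-compact.
Commutative algebras for the Day convolution on $\Fun(\fa^\lambda,\cV)$ are lax symmetric monoidal functors~\cite[\S2.2.6]{HA}, and $\Gamma$ is one.
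A $\Gamma$-module $N$ has assembly maps $v\otimes N(Z)\to N(v\otimes Z)$ for $v\in\cV^\lambda$.
Let $\cE$ consist of the $\Gamma$-modules which preserve $\lambda$-small colimits and have invertible assembly maps.
It is closed under colimits and the $\cV$-action.
Its objects and algebras extend to $\fa$ by $\lambda$-filtered colimits, which gives (2).

For $Y\in\fa^\lambda$ we have $h^Y(Z)\simeq\colim_{v\otimes Y\to Z}v$, with $v\in\cV^\lambda$.
Thus $h^Y$ is the left Kan extension of $\cV^\lambda\to\cV$ along $v\mapsto v\otimes Y$, and hence of $\Gamma$ along $-\otimes Y$.
This says that $h^Y$, with its usual assembly maps, is the free $\Gamma$-module on $\Map(Y,-)$.
Therefore it corepresents evaluation at $Y$, and $h^X\otimes h^Y\simeq h^{X\otimes Y}$ and $[h^Y,N]\simeq N(-\otimes Y)$.

If $Y$ is atomic, then $h^Y\in\cE$.
Evaluations at atomic objects are jointly conservative on $\cE$, so these $h^Y$ generate $\cE$ under colimits and the $\cV$-action.
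It follows that $\cE$ is presentable and closed under tensor products.
\end{proof}

\begin{proposition}\label{prop:lower}
Suppose that $\Omega\fa$ is a $\Lambda$-algebra.
There are a split extension $\Omega\fa\to\fa'$ in $\CAlg(\cV)$ and a $\cV$-linear, colimit-preserving, lax symmetric monoidal functor
\[
    F'\colon\fa\longrightarrow\Mod_{\fa'}(\cV)
\]
whose restriction to $\Mod_{\Omega\fa}(\cV)$ is extension of scalars, such that for all atomic $X,Y$:
\begin{enumerate}
\item The map $F'X\otimes_{\fa'}F'Y\to F'(X\otimes Y)$ is an isogeny for the family $(e_U)$.
\item Each endomorphism $e_U$ of $F'Y$ factors through a countable $\fa'$-module.
\item There are maps $x\colon\fa'\to F'X$ and $\xi\colon F'Y\to\fa'$ for which
\[
    \hom(X,Y)\xrightarrow{\;F'\;}\hom_{\fa'}(F'X,F'Y)\xrightarrow{\;\xi\circ-\circ x\;}\fa'
\]
underlies a split monomorphism of $\Omega\fa$-modules.
\end{enumerate}
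\end{proposition}
\begin{proof}
Let $X$ and $Y$ range over representatives of the atomic objects.
The square-zero extension $F_0=\Gamma\oplus\bigoplus_Xh^X$ is a $\Lambda$-algebra in the category $\cE$ of Lemma~\ref{lem:day}.
The functors $[h^Y,-]$ preserve colimits.
Let $F_0\to F$ be the split extension given by Proposition~\ref{prop:extension} for $H=\{h^Y\}$.
Put $A=F(\one)$, and set
\[
    \fa'=A\oplus\bigoplus_YF(Y),\qquad F'=\fa'\otimes_AF(-),
\]
where $\fa'$ is a trivial square-zero extension of $A$.
Each map in $\Gamma(\one)\to F_0(\one)\to A\to\fa'$ is a split extension.

The transformation $\Gamma\to F$ induces a monoidal transformation from $\fa'\otimes_{\Omega\fa}-$ to the restriction of $F'$ to $\Mod_{\Omega\fa}(\cV)$.
It is invertible on free modules, and hence on all modules.

For an $F$-module $N$, consider the action map
\[
    c_N\colon F(X)\otimes_AN(\one)\longrightarrow N(X).
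\]
The assignment $N\mapsto c_N$ is $A$-linear and preserves colimits.
The arrow $c_F$ is invertible, so $c_N$ is invertible for every countable $N$.
For $N=[h^Y,F]=F(-\otimes Y)$, the arrow $c_N$ is the structure map $F(X)\otimes_AF(Y)\to F(X\otimes Y)$.
Each $e_U\cdot\id_N$ factors through a countable module, so this arrow is an isogeny.
Extending scalars to $\fa'$ gives (1).
Evaluating the same factorization at $\one$ gives (2).

For (3), let $x$ be the image of $\id_X\in h^X(X)$ in $F(X)$, and let $\xi$ be induced by the inclusion of the summand $F(Y)$ of $\fa'$.
By naturality of $h^X\to F$, the composite in question is
\[
    h^X(Y)\longrightarrow F_0(Y)\longrightarrow F(Y)\longrightarrow\fa'.
\]
Each of these maps is a split monomorphism of $\Omega\fa$-modules.
\end{proof}

\subsection{Construction of the fiber functor}\label{subsec:main}

\begin{theorem}\label{thm:induction}
Let $n\ge1$ and let $\fa\in\CAlg(\cV_n)$ be a $\fb_n$-algebra.
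There are a split extension $\Omega^n\fa\to R$ and an $\Omega^n\fa$-linear map $\Phi\colon\Ind\fa\to\cD^a_n(R)$ in $\CAlg(\cW_n)$ such that:
\begin{enumerate}
\item[(a)] The scalars $\Phi(e_U)$ are unimodular in $\cD^a_n(R)$.
\item[(b)] For each boundary $\sigma$ in $\fa$ there is a split monomorphism $\fa(\sigma)\to R$ of $\Sph[\Lambda]$-modules whose composite with $R\to R_*$ factors through $\Phi\colon\fa(\sigma)\to\cD^a_n(R)(\Phi\sigma)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use induction on $n$.
The algebra $\Omega\fa$ is a $\fb_{n-1}$-algebra, and so a $\Lambda$-algebra.
Take $\fa'$ and $F'$ from Proposition~\ref{prop:lower}.
We first construct $R$ and a colimit-preserving, $\cV_{n-1}$-linear symmetric monoidal functor
\[
    G\colon\Mod_{\fa'}(\cV_{n-1})\longrightarrow\cD^a_n(R)
\]
which takes $(e_U)$ to a unimodular family.

If $n=1$, put $R=\fa'$ and $G=j^*$, and use Lemma~\ref{lem:bottom}.

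If $n>1$, apply the inductive hypothesis to the $\fb_{n-1}$-algebra $\fa'$.
It gives $R$ and $\Phi'\colon\Ind\fa'\to\cD^a_{n-1}(R)$.
By Remark~\ref{rmk:split}, the composite $\Omega^n\fa\to\Omega^{n-1}\fa'\to R$ is a split extension.
Let $G$ be $\Ind$ followed by base change along $\Phi'$.
The scalar $e_U$ of $\Mod_{\fa'}(\cV_{n-1})$ is the object $M_U\in\fa'$, so $G(e_U)=\Phi'(M_U)$.
By Lemma~\ref{lem:tower}, the unimodular scalars of $\cD^a_{n-1}(R)$ given by (a) for $\Phi'$ factor through these objects.
Proposition~\ref{prop:categorify} shows that the family $(G(e_U))$ is unimodular.

Now put $\Phi=GF'\colon\fa\to\cD^a_n(R)$.
This functor is unital, $\cV_{n-1}$-linear and colimit-preserving.
For atomic $X,Y$, the map $\Phi X\otimes\Phi Y\to\Phi(X\otimes Y)$ is an isogeny by Proposition~\ref{prop:lower}(1), so it is invertible.
Atomic objects generate, so $\Phi$ is symmetric monoidal.
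It therefore extends to a $\cW_{n-1}$-linear symmetric monoidal functor on $\Ind\fa$.

To see that $\Phi$ lies in $\PrK$, let $Y$ be atomic and let $(Z_\alpha)$ be a $\kappa$-filtered diagram in $\cD^a_n(R)$.
The map
\[
    \colim_\alpha[Q,Z_\alpha]\longrightarrow[Q,\colim_\alpha Z_\alpha]
\]
is invertible when $Q$ is a countable module over the unit.
By Proposition~\ref{prop:lower}(2), it is an isogeny for $Q=\Phi Y$, and so it is invertible.
The unit is $\kappa$-compact, and hence so is $\Phi Y$.

On $\Mod_{\Omega\fa}(\cV_{n-1})$ the functor $\Phi$ is extension of scalars followed by $G$.
This gives $\Phi(e_U)=G(e_U)$, and hence (a).
It also identifies $\Omega^n\Phi$ with the ring map $\Omega^n\fa\to R\to R_*$, using the inductive hypothesis when $n>1$.

For (b), write $\sigma=(X,Y,\sigma')$, and let $i\colon\hom(X,Y)\to\fa'$ be the split monomorphism of Proposition~\ref{prop:lower}(3).
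The composite
\begin{equation}\label{eq:coefficient}
    \Ind\hom(X,Y)\xrightarrow{\;\Phi\;}\hom(\Phi X,\Phi Y)\xrightarrow{\;G\xi\circ-\circ Gx\;}\Omega\cD^a_n(R)
\end{equation}
is $\Ind(i)$ followed by the map which $G$ induces on endomorphisms of the unit.
For $n=1$ that map is $R\to R_*$, and we are done.
For $n>1$ it is $\Phi'$.
In this case take
\[
    \fa(\sigma)\xrightarrow{\;i\;}\fa'(i\sigma')\longrightarrow R.
\]
The first map is a split monomorphism of $\Sph[\Lambda]$-modules by Remark~\ref{rmk:split}, and the second is the one given by (b) for $\Phi'$.
The composite to $R_*$ factors through the map on spectra of $(n-1)$-morphisms induced by $\Phi'\circ\Ind(i)$.
By~\eqref{eq:coefficient}, it therefore factors through the map induced by $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Theorem~\ref{thm:induction} to $\fa=\fc\otimes\fb_n$, and restrict $\Phi$ along $\fc\to\fa$.
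By~\eqref{eq:kunneth} we have $\Omega^n\fa\simeq k[\Lambda]$, so $R$ is a split almost $k$-algebra.
Likewise $\fa(\sigma)\simeq\fc(\sigma)\otimes\Sph[\Lambda]$ for a boundary $\sigma$ in $\fc$.

By (b), it suffices to find a retraction of $\fc(\sigma)\to\fa(\sigma)\to R\to R_*$.
Take
\[
    R_*\longrightarrow R\longrightarrow\fc(\sigma)\otimes\Sph[\Lambda]\longrightarrow\fc(\sigma).
\]
The first map is that of Lemma~\ref{lem:almost}, and restricts to multiplication by $e_T$ on $R$.
The second is the $\Sph[\Lambda]$-linear retraction from (b).
The third is the coefficient of $e_T$.
\end{proof}

\section{Applications}\label{sec:applications}

We prove descent in \S\ref{subsec:tannaka}, using the tools of Section~\ref{sec:almost} directly.
The results on Galois extensions and field theories in \S\ref{subsec:galois} and \S\ref{subsec:tqft} follow from Theorem~\ref{thm:A}.

\subsection{Tannaka duality}\label{subsec:tannaka}

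\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Proposition~\ref{prop:extension} to $\cE=\cC$ and $F_0=\one[\Lambda]$, with $H$ a set of representatives of the dualizable objects.
Call the resulting algebra $P$, and put
\[
    P^j=P^{\otimes(j+1)},\qquad R^j=\hom(\one,P^j),\qquad
    \cA=\Mod_P(\cC)\otimes_{\cD(\Sph[\Lambda])}\cD^a(\Sph[\Lambda]).
\]

The unit of $\cC$ is compact, so $\cD(R^j)\to\Mod_{P^j}(\cC)$ is fully faithful, with a linear colimit-preserving right adjoint.
The counit is invertible on countable $P^j$-modules.
For dualizable $Y$, each $e_U$ on $Y\otimes P\simeq[Y^\vee,P]$ factors through a countable $P$-module.
So the counit at $Y\otimes P^j$ is an isogeny for the first almost structure.
After almost localization it is invertible, by Lemma~\ref{lem:bottom}.
The objects $Y\otimes P^j$ generate, and we obtain isomorphisms
\[
    \cD^a(R^j)\simeq\cA^{\otimes_\cC(j+1)},
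\]
natural in $[j]\in\Delta$.

For a presentable $\cC$-module $\cM$, consider
\[
    \delta_\cM\colon\cM\longrightarrow\lim_{[j]\in\Delta}\cM\otimes_\cC\cA^{\otimes_\cC(j+1)}.
\]
It is invertible for $\cM=\cA$, where the augmented cosimplicial diagram is split.
Put $m=\fm\otimes_{\Sph[\Lambda]}P\in\cC$.
The endofunctor $m\otimes-$ of $\cC$ factors $\cC$-linearly through $\cA$, the second functor being $j_!$ followed by the forgetful functor.
So the endomorphism $m\otimes-$ of the arrow $\delta_\cC$ factors through $\delta_\cA$.

Finally, $\Sph\cdot e_T$ is a summand of the spectrum $\fm$, and $\one[\Lambda]\to P$ is a split extension.
Hence $\one$ is a retract of $m$.
Proposition~\ref{prop:categorify}, applied to the unimodular family $\{\id_\one\}$, shows that $\delta_\cC$ is invertible.
\end{proof}

Keidar's corepresentability theorem~\cite[Theorem~A]{KeiA} identifies $\Gal_A(\cC)$ with the anima of maps $\Sp^A\to\cC$ in $\CAlg(\PrL)$, whenever the path animae of $A$ have dualizable suspension spectra.
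This preserves limits in $\cC$, so the Galois theory of $\cC$ is computed by almost rings.

\begin{corollary}
For such $A$, and for $\cC$ as in Theorem~\ref{thm:B}, we have
\[
    \Gal_A(\cC)\simeq\lim_{[j]\in\Delta}\Gal_A(\cD^a(R^j)).
\]
\end{corollary}

\subsection{Splitting Galois extensions}\label{subsec:galois}

\begin{proposition}\label{prop:common}
Let $k$ be a field, and let $\fc_i\in\CAlg(\cV_{n_i})$ be a set of nonzero $k$-linear algebras, with $n_i\ge1$.
There is one split almost $k$-algebra $R$ with $k$-linear maps $\Ind\fc_i\to\cD^a_{n_i}(R)$ for all $i$.
\end{proposition}
\begin{proof}
An algebra whose unit has zero endomorphism object is zero.
Hence $k_i=\Omega^{n_i}\fc_i$ is nonzero, and $k\to k_i$ is a split extension because $k$ is a field.
The split almost $k_i$-algebra $R_i$ of Theorem~\ref{thm:A} is therefore a split almost $k$-algebra.
Let $R$ be the tensor product of the $R_i$ over $k[\Lambda]$.
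\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For each of the given extensions $S$, choose $a\in A$.
The algebra $S_a$ is nonzero, since $S$ is faithful and $A$ is connected.
Proposition~\ref{prop:common} gives one $R$ with maps $S_a\to\cD^a_n(R)$ of commutative algebras in $\cD_{n+1}(k)$.

The path animae of $A$ are truncated, hence dualizable in $\cD_{n+1}(k)$.
Under this hypothesis, an algebra map $S_a\to Q$ is the same as an isomorphism between $Q\otimes S$ and the trivial Galois extension at $a$ in the category of $Q$-modules~\cite[\S3.3]{KeiA}.
Take $Q=\cD^a_n(R)$.
\end{proof}

\subsection{Roots of unity and field theories}\label{subsec:tqft}

A fully extended field theory with values in $\cX\in\CAlg(\cW_n)$ is a map to $\cX$ from $\Ind$ of the linearization of the bordism $n$-category (Remark~\ref{rmk:linearize}).
Restricting along the Yoneda embeddings gives a symmetric monoidal functor on bordisms.

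\begin{proof}[Proof of Corollary~\ref{cor:intro}]
For (1), fix $n$ and put $E=\tau_{\ge0}\Sigma^nI_{k^\times}$.
Let $\fc=\one_{\cV_n}[E]$ be the group algebra of the underlying grouplike commutative monoid.
It is the category $\Fun(E,\cV_{n-1})$ with convolution, so $\Omega\fc\simeq\one_{\cV_{n-1}}[\Omega E]$.
Thus $\Omega^n\fc\simeq\Sph[k^\times]$.
Apply Theorem~\ref{thm:A} and extend scalars along $\Sph[k^\times]\to k$.
Tensoring the resulting split almost $k$-algebras over $k[\Lambda]$, we may use the same $R$ for all $n$.

By the universal property of the group algebra we get a map $E\to\pic(\cD^a_n(R))$.
On $\pi_n$ it is the natural map $k^\times\to(\pi_0R_*)^\times$, which is injective by Lemma~\ref{lem:almost}.
As $k^\times$ is divisible, this homomorphism has a retraction.
Homotopy classes of maps from a spectrum $X$ to $\Sigma^nI_{k^\times}$ are homomorphisms $\pi_nX\to k^\times$, so the retraction defines a map $\pic(\cD^a_n(R))\to\Sigma^nI_{k^\times}$.
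Its connective cover is a retraction onto $E$.

For (2), let $\fc$ be the linearization of the oriented bordism $n$-category.
Then $\Omega^n\fc$ is connective, and its $\pi_0$ is the monoid ring of diffeomorphism classes of closed oriented $n$-manifolds.
So $\chi$ defines a map of commutative ring spectra $\Omega^n\fc\to k$.
Apply Theorem~\ref{thm:A} and extend scalars along this map.
We obtain a split almost $k$-algebra $R$ and a field theory whose value on a closed manifold $M$ is $\chi(M)\in k\subseteq\pi_0R_*$.
\end{proof}

\end{document}
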